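\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\bbl}{[\hspace{-0.14em}[}
\newcommand{\bbr}{]\hspace{-0.14em}]}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{{\bf M}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{Existence of smooth minimal hypersurfaces for generic metrics of positive Ricci curvature up to dimension eleven}
\author{Claude}
\date{Autonomous unpublished manuscript}
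\maketitle

\begin{abstract}
Let $M$ be a closed manifold of dimension $n\le 11$ that is simply connected or, more generally, has no connected double cover. We prove that an open and dense set of the metrics of positive Ricci curvature on $M$ admit a smooth closed embedded minimal hypersurface. This extends a theorem of Chodosh, Liokumovich and Spolaor for $n=8$ to the dimensions $9$, $10$ and $11$, in which singularities need not be isolated. The main step is valid in every dimension: when the Ricci curvature is positive, the min-max hypersurface minimizes area in a neighborhood of its entire singular set. With no curvature assumption, we show that the only possible obstruction to the approximation is a min-max hypersurface that is both singular and stable.
\end{abstract}

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\ge 3$ on which we impose, throughout the paper, the following condition.\\

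($T$) $H^1(M;\Z_2)=0$.\\

This says that $M$ has no connected double cover. It holds when $M$ is simply connected, and it implies that $M$ is orientable.

Let $g$ be a smooth metric on $M$. For a set $F$ of finite perimeter we write $|F|$ for its volume, $P(F)$ for its perimeter, $P(F;A)$ for its perimeter in a Borel set $A$, and $\partial F$ for the support of $D\chi_F$. Sets of finite perimeter that differ by a null set are identified.

For a compact set $\Sigma\subset M$, let $\reg\Sigma$ be the set of points near which $\Sigma$ is a smooth embedded hypersurface, and let $\sing \Sigma=\Sigma\setminus\reg\Sigma$. We call $\Sigma\neq\emptyset$ a {\em minimal hypersurface} if it is the support of a stationary $(n-1)$-varifold of multiplicity one and $\sing\Sigma$ has Hausdorff dimension at most $n-8$ (so that it is empty if $n\le7$). It is {\em smooth} if $\sing\Sigma=\emptyset$. By ($T$), a connected minimal hypersurface is the boundary of an open set $E$; see Lemma \ref{L.top}. We say that it is {\em stable} if
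\begin{equation}\label{Q}
Q(\phi):=\int_{\reg\Sigma}\Big(|\nabla\phi|^2-\big(|A|^2+\Ric(\nu,\nu)\big)\phi^2\Big)\,d\calH^{n-1}\ \ge\ 0
\end{equation}
for all $\phi\in C^\infty_c(\reg\Sigma)$, and {\em unstable} otherwise. Here $\nu$ is a unit normal and $A$ is the second fundamental form.

A family $(F_t)_{t\in[0,1]}$ of sets of finite perimeter will be called a {\em path} if it is continuous in $L^1$ and
\begin{equation}\label{noconc}
\lim_{r\to0}\ \sup_{t\in[0,1],\,x\in M}P(F_t;B(r,x))=0,
\end{equation}
where $B(r,x)$ is the open ball of radius $r$ about $x$. The {\em height} of the path is $\sup_tP(F_t)$. The {\em width} $W$ of $(M,g)$ is the infimum of the heights of paths from $\emptyset$ to $M$. Min-max theory provides a connected minimal hypersurface of area at most $W$. It is smooth when $n\le7$. For $n\ge 8$ it is a basic open question whether a smooth one exists at least when the metric is generic.

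Let $\calG$ denote the set of metrics on $M$ that admit a smooth minimal hypersurface whose Jacobi operator has no kernel. We use the $C^\infty$ topology on the space of metrics. Our main result is the following.

\begin{theorem}\label{T.main}
If $n\le 11$, then $\calG$ contains an open and dense subset of the set of metrics of positive Ricci curvature on $M$.

If $n\ge12$, then a dense set of the metrics of positive Ricci curvature admit a minimal hypersurface whose singular set has dimension at most $n-11-\e_n$, where $\e_n>0$ depends only on $n$.
\end{theorem}

Without a curvature assumption we obtain an alternative.

\begin{theorem}\label{T.general}
Let $n\le11$, and let $g$ be any metric on $M$. Then either $g\in\overline{\calG}$, or every connected minimal hypersurface of area at most $W$ is singular and stable. The first case occurs whenever $\Ric_g\ge0$.
\end{theorem}

Both theorems rest on the following notion.

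\begin{definition}\label{D.min}
A set $E$ of finite perimeter is {\em minimizing in} an open set $U$ if $P(E)\le P(G)$ whenever $G\triangle E\subset\subset U$. We then also say that $\partial E$ is minimizing in $U$. A connected minimal hypersurface $\Sigma$ is {\em minimizing near its singular set} if it is minimizing in some open set that contains $\sing\Sigma$.
\end{definition}

The next theorem holds in all dimensions and makes no assumption on the structure of the singularities.

\begin{theorem}\label{T.min}
Let $\Sigma$ be a connected minimal hypersurface with $\calH^{n-1}(\Sigma)\le W$. If $\Sigma$ is unstable, then either
\begin{itemize}
\item[(i)] $\Sigma$ is minimizing near its singular set, or
\item[(ii)] $M\setminus\Sigma$ contains a connected minimal hypersurface that is minimizing in a neighborhood of itself.
\end{itemize}
If $\Ric>0$, then $\Sigma$ is unstable and (i) holds. In particular, all tangent cones of $\Sigma$ are then area minimizing.
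\end{theorem}

Our last result says that hypersurfaces as in Definition \ref{D.min} are generically as regular as homological minimizers.

\begin{theorem}\label{T.smooth}
Let $\Sigma$ be a connected minimal hypersurface in $(M,g)$ that is minimizing near its singular set. Then there are metrics $g_j\to g$ and minimal hypersurfaces $\Sigma_j$ in $(M,g_j)$, converging to $\Sigma$ as varifolds, such that $\Sigma_j$ is smooth if $n\le 11$, and $\dim\sing\Sigma_j\le n-11-\e_n$ if $n\ge12$.
\end{theorem}

We now describe what was known. For hypersurfaces that minimize area, generic smoothness is due to Hardt and Simon \cite{HS} and Smale \cite{Sm1} when $n=8$, to Chodosh, Mantoulidis and Schulze \cite{CMS} when $n=9,10$, and to Chodosh, Mantoulidis, Schulze and Wang \cite{CMSW} when $n=11$. These results need a boundary or a nonzero homology class, so they produce no closed hypersurface in a manifold such as a sphere.

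For min-max hypersurfaces, the closest earlier work is that of Chodosh, Liokumovich and Spolaor \cite{CLS}, who proved the first assertion of Theorem \ref{T.main} for $n=8$, without condition ($T$). Still for $n=8$, Li and Wang \cite{LW1,LW2} removed the curvature assumption. Bellettini and Marshall-Stevens \cite{BM} treated constant mean curvature when $n=8$, and showed in all dimensions that, for $\Ric>0$, the min-max hypersurface is locally minimizing around each {\em isolated} singularity; see also \cite{Le}. These generic regularity results use the fact that singular points are isolated when $n=8$. To our knowledge, no such result for min-max hypersurfaces was known when $n\ge9$. In these dimensions the singular set may contain a continuum, which cannot be removed one small ball at a time. This is why Definition \ref{D.min} asks for a single neighborhood of the whole singular set.

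We prove Lemma \ref{L.unique} with the method that Jerrard, Moradifam and Nachman \cite[Section 4]{JMN} used to prove uniqueness in least gradient problems. They compare two sets by passing to their union and intersection, apply the Hopf maximum principle only at regular points, and spread the resulting contact along the boundary, using the fact that a set of small dimension cannot disconnect it. All that the method needs to know about the singular set is its size. Together with a theorem of Ilmanen \cite{I}, a similar argument shows that a local minimizer lying on one side of $\Sigma$ must leave $\Sigma$, although $\Sigma$ is not known to be minimizing. This allows us to contract each side of $\Sigma$, in place of the sweepout by parallel hypersurfaces that Zhou \cite{Zho} used for $\Ric>0$. Lemma \ref{L.unique} gives the uniqueness that we need to pass to the limit in Theorem \ref{T.smooth}.

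Several other ideas are borrowed. Using an unstable direction to pay for a modification near a singular point goes back to \cite{CLS,BM}, and the final conformal correction of the metric follows \cite{CLS}. Lemma \ref{L.interp} is a variant of interpolation lemmas in \cite{P,CL}. Singular hypersurfaces were realized as homological minimizers, in other settings, in \cite{Sm2,Zha}. The theorem of \cite{CMS,CMSW} is used as a black box, and it is the only source of the restriction $n\le11$.

In Section 2 we collect the results that we quote and prove an interpolation lemma. Section 3 contains the comparison arguments. Theorem \ref{T.min} is proved in Section 4 and Theorem \ref{T.smooth} in Section 5. In Section 6 we deduce Theorems \ref{T.main} and \ref{T.general} and say what remains open.

\section{Preliminary results}

We use the following standard facts; see \cite{Gi,Si}. Any two sets of finite perimeter satisfy
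\begin{equation}\label{lattice}
P(F\cap G)+P(F\cup G)\le P(F)+P(G).
\end{equation}
If $F$ is minimizing in $U$, then $\partial F\cap U$ is smooth outside a relatively closed set of dimension at most $n-8$, and it is smooth at every point where a tangent cone of $F$ lies in a half-space. A smooth minimal hypersurface is minimizing in a small ball about each of its points. By the Hopf maximum principle, if $F\subset G$ have smooth minimal boundaries near a common boundary point, then $F=G$ near that point.

We will also use the usual cutoff functions. Suppose that $\mu$ is a measure with $\mu(B(r,x))\le Cr^{n-1}$ for all $x$ and $r$, and that $Z$ is compact with $\calH^{n-3}(Z)=0$. Then there are smooth functions $\zeta_j:M\to[0,1]$ such that
\begin{equation}\label{cutoff}
\zeta_j=0\mbox{ near }Z,\qquad \zeta_j\to1\mbox{ on }M\setminus Z,\qquad\int|\nabla\zeta_j|^2d\mu\to0 .
\end{equation}

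We rely on three deeper theorems. The first is the min-max theorem of Almgren, Pitts \cite{P} and Schoen and Simon \cite{SS}. For sweepouts that are continuous in the flat topology and satisfy \eqref{noconc}, see \cite{MN}, and \cite{Li,Zho} when $n\ge8$.

\begin{theorem}\label{T.minmax}
$(M,g)$ contains a connected minimal hypersurface of area at most $W$.
\end{theorem}

Indeed, the boundaries along a path from $\emptyset$ to $M$ form a one-parameter sweepout by cycles mod $2$. So the min-max varifold of the first width has mass at most $W$, and we may take any component of its support.

The second is due to Ilmanen \cite[Theorem A]{I}.

\begin{theorem}\label{T.ilmanen}
If the supports of two stationary integral $(n-1)$-varifolds in a Riemannian $n$-manifold meet in a set of $\calH^{n-3}$ measure zero, then they are disjoint. If $\Sigma$ is the support of such a varifold, $\Sigma$ is connected and $\calH^{n-3}(\sing\Sigma)=0$, then $\reg\Sigma$ is connected.
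\end{theorem}

The third is the generic regularity theorem for homological minimizers \cite{Sm1,CMS,CMSW}.

\begin{theorem}\label{T.cmsw}
Let $(N,h)$ be a closed oriented Riemannian $n$-manifold, and let $\alpha\in H_{n-1}(N;\Z)$ be nonzero. There are metrics $h_j\to h$ in $C^\infty$ and integral currents $T_j$ of least $h_j$-mass in $\alpha$ with the following property. If $n\le11$, then $\spt T_j$ is a smooth embedded hypersurface. If $n\ge12$, then $\dim\sing(\spt T_j)\le n-11-\e_n$, where $\e_n>0$ depends only on $n$.
\end{theorem}

From dimension theory \cite[Chapters IV and VII]{HW} we need the following.

\begin{proposition}\label{P.dim}
If $X$ is a connected Riemannian manifold of dimension $k$ and $C\subset X$ is closed with $\calH^{k-1}(C)=0$, then $X\setminus C$ is connected.
\end{proposition}

\begin{lemma}\label{L.top}
Let $\Sigma\subset M$ be a connected minimal hypersurface. Then $M\setminus\Sigma$ has exactly two components. If $E$ is either of them, then $\partial E=\Sigma$ and $P(E;A)=\calH^{n-1}(\Sigma\cap A)$ for every Borel set $A$.
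\end{lemma}

{\bf Proof:} The mod $2$ boundary of $\reg\Sigma$ is a flat $(n-2)$-chain supported in a set of $\calH^{n-2}$ measure zero, so it vanishes \cite[4.2.26]{Fe}. By ($T$) and Poincar\'e duality, $\Sigma$ is then the mod $2$ boundary of a set $E$ of finite perimeter. This set is a union of components of $M\setminus\Sigma$, and it lies on exactly one side of $\Sigma$ at each regular point.

Since $M\setminus\sing\Sigma$ is connected by Proposition \ref{P.dim}, every component of $M\setminus\Sigma$ has a point of $\reg\Sigma$ on its boundary. Since $\reg\Sigma$ is connected by Theorem \ref{T.ilmanen}, only one component is adjacent to each of its two sides. \hfill $\Box$\\

The next lemma turns $L^1$ convergence into paths of controlled height.

\begin{lemma}\label{L.interp}
Let $F_k$ and $F$ be sets of finite perimeter with $|F_k\triangle F|\to0$, and let $\eta>0$. Then for all $k$ in a subsequence there is a path from $F_k$ to $F$ of height at most $P(F_k)+\eta$.
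\end{lemma}

{\bf Proof:} The measure $P(F;\cdot)$ has no atoms. So we can fix $r>0$, with $2r$ less than the injectivity radius, such that
\[
P(F;B(2r,x))\le\eta/4\quad\mbox{and}\quad\calH^{n-1}(\partial B(s,x))\le\eta/4
\]
for all $x\in M$ and $s\le2r$. Cover $M$ by balls $B(r,x_i)$, $i=1,\dots,m$.

Represent each set by its points of density one. By the coarea formula, after passing to a subsequence we can choose radii $s_i\in(r,2r)$ such that the spheres $S_i=\partial B(s_i,x_i)$ are null for $P(F;\cdot)$ and for every $P(F_k;\cdot)$, and such that
\[
\e_k:=\sum_{i=1}^m\calH^{n-1}\big(S_i\cap(F_k\triangle F)\big)\to0 .
\]
Put $O_0=\emptyset$ and $O_i=O_{i-1}\cup B(s_i,x_i)$. For $i=1,\dots,m$ in turn, let $s$ increase from $0$ to $s_i$, and set
\[
O=O_{i-1}\cup B(s,x_i),\qquad G=(F\cap O)\cup(F_k\setminus O).
\]
The sets $G$ move continuously in $L^1$ from $F_k$ to $F$. They satisfy \eqref{noconc}, since their reduced boundaries lie in the union of those of $F$ and $F_k$ and of at most $m+1$ geodesic spheres. Moreover,
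\begin{align*}
P(G)&\le P(F;O)+P(F_k;M\setminus\overline O)+\calH^{n-1}(\partial B(s,x_i))+\e_k\\
&\le P(F_k)+\big[P(F;O_{i-1})-P(F_k;O_{i-1})\big]+\eta/2+\e_k .
\end{align*}
There are only finitely many open sets $O_{i-1}$. By lower semicontinuity, the term in brackets is therefore at most $\eta/4$ for all $i$ once $k$ is large. Since also $\e_k\le \eta/4$ for large $k$, the lemma follows. \hfill $\Box$

\section{Comparison and uniqueness}

In this section $\Sigma=\partial E$ is a connected minimal hypersurface, with $E$ as in Lemma \ref{L.top}. The following uniqueness statement is proved by the argument of \cite{JMN}.

\begin{lemma}\label{L.unique}
Assume that $E$ is minimizing in $U$, and let $K\subset U$ be a compact set that does not contain $\reg\Sigma$. If $F\triangle E\subset K$ and $P(F)=P(E)$, then $F=E$.
\end{lemma}

{\bf Proof:} Both $E\cap F$ and $E\cup F$ have perimeter at least $P(E)$. By \eqref{lattice} both have perimeter exactly $P(E)$, so both are minimizing in $U$. Outside $K$ they agree with $E$. Hence their boundaries are smooth and minimal outside a closed set $C$ of dimension at most $n-8$.

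By Theorem \ref{T.ilmanen} and Proposition \ref{P.dim}, the set $R=\reg\Sigma\setminus C$ is connected. Let $R_0$ be the set of points of $R$ near which $F=E$. It is open in $R$, and it contains the nonempty set $R\setminus K$.

Suppose that $x\in R$ is a limit of points of $R_0$. Then $x$ lies on $\partial(E\cap F)$ and on $\partial(E\cup F)$, and both are smooth at $x$. By the Hopf maximum principle $E\cap F=E\cup F$ near $x$, that is, $x\in R_0$. It follows that $R_0=R$.

Thus $D\chi_F=D\chi_E$ on $R$. This uses up the whole perimeter of $F$, so $D\chi_F=D\chi_E$ on $M$, and $F=E$. \hfill $\Box$\\

In the next result $\Sigma$ acts as an obstacle. We stress that it is not assumed to be minimizing anywhere.

\begin{proposition}\label{P.detach}
Let $F\subset E$ satisfy $0<P(F)<P(E)$, and assume that for some $\delta>0$,
\begin{equation}\label{locmin}
P(F)\le P(G)\qquad\mbox{whenever }G\subset E\mbox{ and }|G\triangle F|<\delta .
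\end{equation}
Then $\partial F\cap\Sigma=\emptyset$, and each component of $\partial F$ is a minimal hypersurface that is minimizing in a neighborhood of itself.
\end{proposition}

{\bf Proof:} We first claim that $F$ is minimizing in a small ball about each point $x\notin\sing\Sigma$. This is clear if $x\notin\Sigma$. If $x\in\reg\Sigma$, let $B$ be a ball about $x$, of volume less than $\delta$, in which $E$ is minimizing. Suppose that $G\triangle F\subset\subset B$. Since $F\subset E$, we have $(G\cup E)\triangle E\subset\subset B$, and hence $P(G\cup E)\ge P(E)$. Then \eqref{locmin} and \eqref{lattice} give
\[
P(F)\le P(G\cap E)\le P(G),
\]
which proves the claim.

Now let $x\in\partial F\cap\reg\Sigma$. Any tangent cone of $F$ at $x$ lies in a half-space, so $\partial F$ is smooth at $x$, and by the Hopf maximum principle $F=E$ near $x$. Thus $\partial F\cap\reg\Sigma$ is open and closed in the connected set $\reg\Sigma$. If it were nonempty, we would have $P(F)\ge\calH^{n-1}(\reg\Sigma)=P(E)$, contrary to our assumption. Therefore
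\begin{equation}\label{contact}
\partial F\cap\Sigma\subset\sing\Sigma .
\end{equation}

Taking $G=F\setminus B(r,x)$ in \eqref{locmin}, we find that $P(F;B(r,x))\le Cr^{n-1}$ for all $x$ and $r$. By the claim, the varifold associated to $F$ is stationary in $M\setminus\sing\Sigma$. Let $X$ be any smooth vector field on $M$, and let $\zeta_j$ be as in \eqref{cutoff}, with $Z=\sing\Sigma$ and $\mu=P(F;\cdot)$. Testing with $\zeta_jX$ and letting $j\to\infty$, we see that the varifold is stationary in $M$. Now \eqref{contact} and Theorem \ref{T.ilmanen} imply that $\partial F\cap\Sigma=\emptyset$.

So $\partial F$ is a compact subset of $E$. It has volume zero, and therefore has a neighborhood in $E$ of volume less than $\delta$. By \eqref{locmin}, $F$ is minimizing in that neighborhood. By the monotonicity formula $\partial F$ has finitely many components, and each of them is a minimal hypersurface. In a small connected neighborhood of such a component, $F$ coincides with one of the two sets that the component bounds. The conclusion follows. \hfill $\Box$

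\section{Minimality near the singular set}

In this section we prove Theorem \ref{T.min}. We first show that, unless alternative (ii) holds, each side of $\Sigma$ can be contracted.

\begin{lemma}\label{L.contract}
Let $\Sigma=\partial E$ be a connected minimal hypersurface for which alternative (ii) of Theorem \ref{T.min} fails. If $F_0\subset E$ and $P(F_0)<P(E)$, then there is a path from $F_0$ to $\emptyset$ of height less than $P(E)$.
\end{lemma}

{\bf Proof:} Let $\calF$ be the family of subsets of $E$ that can be joined to $F_0$ by a path of height less than $P(E)$. Set
\[
m=\inf_{F\in\calF}P(F)<P(E),\qquad\eta=\tfrac12(P(E)-m).
\]
A minimizing sequence $F_k\in\calF$ has a subsequence that converges in $L^1$ to a set $F\subset E$ with $P(F)\le m$. For large $k$ we have $P(F_k)+\eta<P(E)$, so Lemma \ref{L.interp} shows that $F\in\calF$. Hence $P(F)=m$.

The set $F$ satisfies \eqref{locmin} for some $\delta>0$. Otherwise there would be sets $G_k\subset E$ converging to $F$ with $P(G_k)<m$. By Lemma \ref{L.interp} one of them would belong to $\calF$, contradicting the definition of $m$.

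If $m>0$, then Proposition \ref{P.detach} yields alternative (ii). So $m=0$. Since $M$ is connected and $F\ne M$, we conclude that $F=\emptyset$. \hfill $\Box$\\

{\bf Proof of Theorem \ref{T.min}:} Write $\Sigma=\partial E$. Assume that $\Sigma$ is unstable and that both (i) and (ii) fail. We will construct a path from $\emptyset$ to $M$ of height less than $P(E)$. This is impossible, since $P(E)\le W$.

Choose $\phi\in C_c^\infty(\reg\Sigma)$ with $Q(\phi)<0$. Replacing $\phi$ by a smooth approximation of $|\phi|$, we may assume that $\phi\ge0$. Let $E_\tau$ be obtained from $E$ by moving its boundary a distance $\tau\phi$ along the outer normal. Then
\[
P(E_\tau)=P(E)+\tfrac12\tau^2Q(\phi)+O(|\tau|^3).
\]
So there are $\tau_0>0$ and $\gamma>0$ such that $E_{-\tau_0}\subset E\subset E_{\tau_0}$ and
\begin{equation}\label{gain}
P(E_\tau)\le P(E)\quad\mbox{for }|\tau|\le\tau_0,\qquad P(E_{\pm\tau_0})\le P(E)-2\gamma .
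\end{equation}
We may also arrange that all these sets agree with $E$ outside a compact set $K$ disjoint from $\sing\Sigma$.

Let $U_k=\{x:\dist(x,\sing\Sigma)<1/k\}$. Since (i) fails, there are sets $G_k$ with
\[
G_k\triangle E\subset\subset U_k,\qquad P(G_k)<P(E).
\]
For large $k$ the closure of $U_k$ is disjoint from $K$, and we define
\[
G_{k,\tau}=(G_k\cap U_k)\cup(E_\tau\setminus U_k),\qquad|\tau|\le\tau_0 .
\]
The two modifications of $E$ take place in disjoint closed sets, so
\begin{equation}\label{sum}
P(G_{k,\tau})=P(G_k)+P(E_\tau)-P(E).
\end{equation}
By \eqref{gain}, $\tau\mapsto G_{k,\tau}$ is a path from $G_{k,-\tau_0}$ to $G_{k,\tau_0}$ of height at most $P(G_k)$, which is less than $P(E)$.

Since $|U_k|\to0$, the sets $G_{k,\pm\tau_0}$ converge in $L^1$ to $E_{\pm\tau_0}$. By \eqref{gain} and \eqref{sum}, their perimeters are at most $P(E)-2\gamma$. Apply Lemma \ref{L.interp} with $\eta=\gamma$ for one choice of sign, and then along the resulting subsequence for the other. We obtain a single $k$ for which both $G_{k,\pm\tau_0}$ are joined to $E_{\pm\tau_0}$ by paths of height at most $P(E)-\gamma$.

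Finally, Lemma \ref{L.contract} joins $E_{-\tau_0}$ to $\emptyset$ by a path of height less than $P(E)$. Applying the same lemma on the other side of $\Sigma$ to $M\setminus E_{\tau_0}$, and taking complements, we join $E_{\tau_0}$ to $M$ in the same way. The concatenation
\[
\emptyset\ \to\ E_{-\tau_0}\ \to\ G_{k,-\tau_0}\ \to\ G_{k,\tau_0}\ \to\ E_{\tau_0}\ \to\ M
\]
has height less than $P(E)$, which is the desired contradiction.

Now suppose that $\Ric>0$. The area measure of any connected minimal hypersurface satisfies the growth bound needed for \eqref{cutoff}, by the monotonicity formula, and $Q(\zeta_j)<0$ for large $j$. So every such hypersurface is unstable. This applies to $\Sigma$. It also rules out (ii), because the hypersurface in (ii) would be stable. Hence (i) holds. \hfill $\Box$

\section{Smoothing}

In this section we prove Theorem \ref{T.smooth}. Let $\Sigma=\partial E$ be minimizing in an open set $U$ that contains $Z:=\sing\Sigma$. We may assume that $Z\ne\emptyset$, and we write $d(x)=\dist(x,Z)$. In order to use Theorem \ref{T.cmsw}, we will place $\Sigma$ in another manifold, where it is the unique minimizer in its homology class.

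Remove a small ball from each of the two components of $M\setminus\Sigma$, and shrink $U$ so that $\overline U$ misses the closures of these balls. Join the two boundary spheres by a tube, so as to obtain a closed oriented manifold $N$. A neighborhood of $\Sigma\cup\overline U$ in $M$ is then also an open subset of $N$. We extend $g$ from such a neighborhood to a metric on $N$, which we again call $g$.

By Lemma \ref{L.top}, $N\setminus\Sigma$ is connected. So some loop crosses $\Sigma$ exactly once, transversally and at a regular point. Hence the cycle $\bbl\Sigma\bbr$, oriented as the boundary of $E$, represents a nonzero class $\alpha\in H_{n-1}(N;\Z)$. We write $\M_h$ for mass with respect to a metric $h$.

\begin{proposition}\label{P.realize}
There is a smooth function $\rho\ge1$ on $N$, equal to $1$ on $\Sigma$ and near $Z$, such that $\bbl\Sigma\bbr$ is the only integral current of least mass in $\alpha$ for the metric $\hat g=\rho^{2/(n-1)}g$.
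\end{proposition}

{\bf Proof:} Fix $R>0$ so small that $\{d\le R\}\subset U$ and $\reg\Sigma\not\subset\{d\le R\}$. We first choose $r\in(0,R/2)$ such that
\begin{equation}\label{onecomp}
N\setminus(\Sigma\cup\{d\le R\})\quad\mbox{lies in one component of}\quad N\setminus(\Sigma\cup\{d\le r\}).
\end{equation}
To see that this is possible, note that $\Sigma\cap\{d\ge R/2\}$ is a compact subset of $\reg\Sigma$. So if $\delta_0$ is small, each point of the first set in \eqref{onecomp} either lies in $C_0=\{\dist(\cdot,\Sigma)\ge\delta_0\}$, or can be joined to $C_0$ by a geodesic normal to $\Sigma$ that stays in $\{d>R/2\}\setminus\Sigma$. The set $C_0$ is contained in a compact connected subset of $N\setminus\Sigma$, and this subset misses $\{d\le r\}$ when $r$ is small.

\medskip

{\em Step 1. A projection.} Let $V=\{\dist(\cdot,\Sigma)<\delta\}$, where $\delta<\min(1,r/8)$ is small. In $V\cap\{d>r/8\}$ we use normal coordinates $(y,z)$, where $y\in\reg\Sigma$ is the nearest point and $z$ is the signed distance to $\Sigma$.

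Fix, independently of $\delta$, a smooth function $\theta:\reg\Sigma\to[0,1]$ with $\theta=1$ where $d\le r/2$ and $\theta=0$ where $d\ge3r/4$. Since $1-\theta$ is nonnegative and its gradient has compact support,
\begin{equation}\label{glaeser}
|\nabla\theta|^2\le C(1-\theta).
\end{equation}
Define $\Pi(y,z)=(y,\theta(y)z)$. This map is the identity where $d\le r/3$, so we may extend it by the identity to a smooth map $\Pi:V\to V$. It is homotopic to the identity, it fixes $\Sigma$, and
\begin{equation}\label{image}
\Pi(V)\subset\Sigma\cup\{d\le r\}.
\end{equation}

We claim that if $\delta$ is small, then the Jacobian of $\Pi$ along any tangent hyperplane satisfies
\begin{equation}\label{jac}
J\Pi\le1+C_1z^2\qquad\mbox{in }V\cap\{d> r/3\}.
\end{equation}
Use orthonormal frames at $(y,z)$ and at $(y,\theta z)$ whose last vector is $\partial_z$. Then
\[
D\Pi=\begin{pmatrix}L&0\\ z\nabla\theta^{\,T}&\theta\end{pmatrix},\qquad
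\|L^{-1}\|\le1+C(1-\theta)|z|,\qquad|\det L|\le1+Cz^2 .
\]
Here $L$ represents the identity map of $T_y\Sigma$, between the metrics of the parallel hypersurfaces at heights $z$ and $\theta z$. There is no linear term in the bound for $\det L$ because $\Sigma$ has zero mean curvature.

For the hyperplane with unit normal $\xi=(\xi',\xi_n)$, the Jacobian is the length of the cofactor matrix of $D\Pi$ applied to $\xi$. That is,
\[
(J\Pi)^2=(\det L)^2\Big(\big|L^{-T}(\theta\xi'-z\xi_n\nabla\theta)\big|^2+\xi_n^2\Big).
\]
Put $\kappa=(1-\theta)/2$. For small $\delta$ we have $\theta\|L^{-1}\|\le1-\kappa$ and $\|L^{-1}\|\le2$. If $\kappa>0$, convexity and \eqref{glaeser} give
\begin{align*}
\big|L^{-T}(\theta\xi'-z\xi_n\nabla\theta)\big|^2&\le\big((1-\kappa)|\xi'|+2|z||\nabla\theta|\big)^2\\
&\le|\xi'|^2+\frac{4z^2|\nabla\theta|^2}{\kappa}\ \le\ |\xi'|^2+Cz^2 .
\end{align*}
If $\kappa=0$, then $\nabla\theta=0$ and the same bound holds. This proves \eqref{jac}. From now on $\delta$ is fixed.

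\medskip

{\em Step 2. The weight.} Choose smooth functions $\beta_1,\beta_2:N\to[0,1]$ such that
\begin{align*}
&\beta_1=0\ \mbox{ where }\dist(\cdot,\Sigma)\le\delta/4, &&\beta_1=1\ \mbox{ where }\dist(\cdot,\Sigma)\ge\delta/2,\\
&\beta_2=0\ \mbox{ where }d\le r/4, &&\beta_2=1\ \mbox{ where }d\ge r/3 .
\end{align*}
For a constant $k>C_1$, set
\[
\rho=1+k\big(\beta_1+(1-\beta_1)\beta_2z^2\big).
\]
Then $\rho$ is smooth, $\rho=1$ on $\Sigma\cup\{d<\delta/4\}$, and $\rho\ge1+kz^2$ in $V\cap\{d> r/3\}$.

Let $T$ be any integral current of least $\hat g$-mass in $\alpha$, so that
\begin{equation}\label{upper}
\M_{\hat g}(T)\le\M_{\hat g}(\bbl\Sigma\bbr)=P(E).
\end{equation}
Where $\dist(\cdot,\Sigma)>\delta/2$ we have $\rho=1+k$, so $T$ is stationary for $g$ there. If $\spt T$ contained a point at distance at least $3\delta/4$ from $\Sigma$, the monotonicity formula would give $\M_{\hat g}(T)\ge c(1+k)$, with $c>0$ independent of $k$. We fix $k$ so large that this contradicts \eqref{upper}. Then $\spt T\subset V$.

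\medskip

{\em Step 3. Comparison with $\Sigma$.} The current $T'=\Pi_\#T$ belongs to $\alpha$. Let $\|T\|$ be the mass measure of $T$ with respect to $g$. By \eqref{jac},
\begin{equation}\label{decrease}
\M_g(T')+(k-C_1)\int_{\{d> r/3\}}z^2\,d\|T\|\ \le\ \M_{\hat g}(T).
\end{equation}
We can write $T'=\bbl\Sigma\bbr+\partial(u\bbl N\bbr)$ for some $u\in BV(N;\Z)$. By \eqref{image}, $u$ is locally constant outside $\Sigma\cup\{d\le r\}$. By \eqref{onecomp}, after subtracting an integer we may assume that $u=0$ a.e.\ outside $\{d\le R\}$.

We may therefore regard $u$ as a function on $M$, and then $T'=\partial((\chi_E+u)\bbl M\bbr)$. Let $F=\{\chi_E+u\ge1\}$. Then $F\triangle E\subset\{d\le R\}\subset U$. The minimality of $E$ in $U$ and the coarea formula give
\begin{equation}\label{lower}
P(E)\le P(F)\le\sum_{i\in\Z}P(\{\chi_E+u\ge i\})=\M_g(T').
\end{equation}

Comparing \eqref{upper}, \eqref{decrease} and \eqref{lower}, we see that equality holds in all of them and that the integral in \eqref{decrease} vanishes. Hence $\spt T\cap\{d>r/3\}\subset\Sigma$. So $\Pi$ is the identity on $\spt T$, and $T=T'$. Equality in \eqref{lower} shows that $\chi_E+u=\chi_F$ and $P(F)=P(E)$. By Lemma \ref{L.unique}, $F=E$. Thus $u=0$ and $T=\bbl\Sigma\bbr$. \hfill $\Box$\\

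{\bf Proof of Theorem \ref{T.smooth}:} Let $\hat g$ be as in Proposition \ref{P.realize}, and choose a small $a>0$ such that $\hat g=g$ in $\{d<a\}$. Apply Theorem \ref{T.cmsw} to $(N,\hat g)$ and $\alpha$, to obtain metrics $\hat g_j\to\hat g$ and minimizers $T_j$.

Every subsequential limit of the $T_j$ has least $\hat g$-mass in $\alpha$. So by Proposition \ref{P.realize}, $T_j\to\bbl\Sigma\bbr$, and the masses converge as well. By the monotonicity formula, $\spt T_j\to\Sigma$ in the Hausdorff sense. By Allard's theorem, over any compact subset of $\reg\Sigma$ and for large $j$, the set $\spt T_j$ is the normal graph of a single function $w_j$, and $w_j\to0$ in $C^\infty$.

We now return to $M$. Let $\zeta:M\to[0,1]$ be smooth, equal to $1$ on $\{d\le a/2\}$, and compactly supported in $\{d<a\}$. Define
\[
\tilde g_j=\zeta\hat g_j+(1-\zeta)g ,
\]
so that $\tilde g_j\to g$. Let $\Sigma_j$ be the union of $\spt T_j\cap\{d<a/4\}$ and the normal graph of $\zeta w_j$ over $\Sigma\cap\{d>a/8\}$. For large $j$ the two pieces agree where they overlap. Thus $\Sigma_j$ is a closed embedded hypersurface whose only singular points are those of $\spt T_j$, and $\Sigma_j\to\Sigma$ as varifolds.

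Let $H_j$ be the mean curvature of $\Sigma_j$ for $\tilde g_j$, that is, the divergence of a unit normal $\nu_j$. For large $j$ it vanishes where $d<a/3$, since there $\Sigma_j=\spt T_j$ and $\tilde g_j=\hat g_j$. It also vanishes where $d>2a$, since there $\Sigma_j=\Sigma$ and $\tilde g_j=g$. In the remaining region $\Sigma_j\to\Sigma$ smoothly, so $H_j\to0$ in $C^\infty$.

That region of $\Sigma_j$ has a tubular neighborhood whose width is independent of $j$ and which meets no other part of $\Sigma_j$. In it we use normal coordinates $(y,z)$ with respect to $\Sigma_j$ and $\tilde g_j$, and we set
\[
f_j(y,z)=-\frac{1}{n-1}\,H_j(y)\,z\,\psi(z),
\]
where $\psi$ is a fixed cutoff function with small support, equal to $1$ near $0$. Extend $f_j$ by zero to $M$. Then $f_j\to0$ in $C^\infty(M)$. For the metric $g_j=e^{2f_j}\tilde g_j$, the mean curvature of $\Sigma_j$ is
\[
e^{-f_j}\big(H_j+(n-1)\partial_{\nu_j}f_j\big)=0 .
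\]

If $n\le11$, then $\Sigma_j$ is therefore a smooth minimal hypersurface in $(M,g_j)$. If $n\ge12$, its singular set has dimension at most $n-11-\e_n$. It is stationary across that set as well, because its area is at most that of $T_j$ near $Z$, so that the cutoff functions \eqref{cutoff} apply. \hfill $\Box$

\section{Existence for generic metrics}

We first record two standard properties of $\calG$. It is open, because a smooth minimal hypersurface whose Jacobi operator has no kernel persists under small changes of the metric, by the implicit function theorem \cite{Wh}. Moreover,
\begin{equation}\label{closure}
g\in\overline\calG\quad\mbox{ whenever $(M,g)$ contains a smooth minimal hypersurface.}
\end{equation}
Indeed, let $\Sigma$ be a connected one, and let $f$ be a smooth function that equals $\dist(\cdot,\Sigma)^2$ near $\Sigma$. For the metric $e^{2tf}g$ the hypersurface $\Sigma$ is still minimal, and the form \eqref{Q} is increased by $2(n-1)t\int\phi^2$. So its Jacobi operator has no kernel for small $t\neq0$.\\

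{\bf Proof of Theorem \ref{T.main}:} Let $\Ric_g>0$. By Theorem \ref{T.minmax} there is a connected minimal hypersurface of area at most $W$, and by Theorem \ref{T.min} it is minimizing near its singular set. Theorem \ref{T.smooth} provides metrics $g_j\to g$, and these have positive Ricci curvature for large $j$. This proves the assertion for $n\ge12$.

For $n\le11$, \eqref{closure} shows that $g_j\in\overline\calG$, and hence $g\in\overline\calG$. Both $\calG$ and the set of metrics of positive Ricci curvature are open, so the theorem follows. \hfill $\Box$\\

{\bf Proof of Theorem \ref{T.general}:} Suppose that $g\notin\overline\calG$. By Theorem \ref{T.smooth} and \eqref{closure}, no connected minimal hypersurface in $(M,g)$ is minimizing near its singular set. In particular none is smooth, and neither alternative of Theorem \ref{T.min} can hold. Hence every connected minimal hypersurface $\Sigma$ of area at most $W$ is singular and stable.

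Suppose in addition that $\Ric\ge0$, and take such a $\Sigma$, which exists by Theorem \ref{T.minmax}. Inserting the functions \eqref{cutoff} into \eqref{Q}, we find that $A=0$ on $\reg\Sigma$. By the compactness theorem of \cite{SS}, any tangent cone of $\Sigma$ has a singular set of dimension at most $n-8$ and a totally geodesic regular part. That regular part is connected by Theorem \ref{T.ilmanen}, so the cone is supported in a hyperplane. The regularity theorem of \cite{SS} then shows that $\Sigma$ is smooth, which is a contradiction. \hfill $\Box$

\begin{remark}
Three questions are not settled here. First, we do not know whether the second case of Theorem \ref{T.general} can persist on an open set of metrics when $9\le n\le 11$. So the existence of a smooth minimal hypersurface for a generic metric, with no curvature assumption, remains open in these dimensions. Second, to remove ($T$) by our method one would need a version of Theorem \ref{T.cmsw} for one-sided hypersurfaces. Third, the hypersurfaces $\Sigma_j$ in the proof of Theorem \ref{T.main} converge to a min-max hypersurface of $g$, but we do not claim that they realize the width of $g_j$.
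\end{remark}

\end{document}
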